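# Folkman numbers are almost exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Folkman number $f(k;r)$ is the least order of a $K_{k+1}$-free graph in which every $r$-colouring of the edges contains a monochromatic $K_k$. We prove that $f(k;2)\le 2^{O(k\log k)}$. This improves the bound $2^{O(k^3)}$ of Balogh and Samotij and shows that $\log f(k;2)=k^{1+o(1)}$. For any number of colours, we improve their bound $R^{O(k^2)}$ to $R^{O(k)}$, where $R$ is the $r$-colour Ramsey number of $K_k$.

## 1. Introduction

Folkman [7] proved that $f(k;2)$ is finite, and Nešetřil and Rödl [11] extended this to all $r$. Let $R=R(k;r)\le r^{rk}$ be the $r$-colour Ramsey number of $K_k$. Using hypergraph containers, Rödl, Ruciński and Schacht [13] proved that $f(k;r)\le k^{400k^4}R^{40k^2}$. The best previous bound that we know of is due to Balogh and Samotij [2]:
$$f(k;r)\le R^{O(k^2)}.$$
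Since $f(k;r)\ge R$, for two colours this left the range
$$2^{k/2}\le f(k;2)\le 2^{O(k^3)}.$$
See [5, 13] for discussion of this gap. We determine the correct power of $k$ in the exponent.

**Theorem 1.** There is an absolute constant $C$ such that $f(k;2)\le k^{Ck}$ for all $k\ge2$. In particular, $\log f(k;2)=k^{1+o(1)}$.

**Theorem 2.** There is an absolute constant $C$ such that $f(k;r)\le R(k;r)^{Ck}\le r^{Crk^2}$ for all $k\ge3$ and $r\ge2$.

We do not decide whether $f(k;2)\le 2^{O(k)}$. Theorem 1 misses this by a factor of $\log k$ in the exponent.

**Methods and credit.** Campos and Samotij [4] construct containers by conditioning a random set on being independent. They then condition further on a small fingerprint, until the occupation probabilities of single elements are under control. The probability of the conditioning event bounds the size of the fingerprint, and the uniformity of the hypergraph plays no role.

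Our proof of Theorem 2 has a conditioning step in a similar spirit, on coloured random graphs, with a different kind of fingerprint. An $\varepsilon$-fraction of the edges sees only an $\varepsilon^{\Theta(k^2)}$-fraction of the $k$-cliques. We record all edges at an $\varepsilon$-fraction of the *vertices*, which costs only $\varepsilon^{k-2}$. The entropy formulation is related to those of Kozma and Samotij [9] and Tao [14]. The capping of weights follows Conlon and Gowers [6].

Theorem 1 is proved independently, by alternating two steps.

- The first step makes the Ramsey property hold on all fairly dense vertex sets. In the spirit of [1, 4], it uses containers for a global, non-uniform family, namely the non-Ramsey vertex sets. Here the containers can be written down directly.
- The second step takes the clique size from $s$ to $2s$ or to $s+1$.

Nenadov [10] recently used such an amplify-and-double scheme, with dependent random choice [8], for induced Ramsey numbers. Our Lemma 4 is a version of his Lemma 2.2, which builds on Brown and Rödl [3], modified to preserve the clique number. The main new ingredient is the construction in Section 3, which keeps the clique number equal to the size of the monochromatic clique.

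## 2. Gluing and amplification

In Sections 2–4 all colourings are red/blue, and a single vertex is both a red and a blue $K_1$. The *density* of a subset is its size divided by the size of the ground set.

An **$(s,\delta;m,N)$-graph** is a graph with the following properties:

- its vertices are partitioned into $m$ independent *classes*, each of size $N$;
- it contains no $K_{s+1}$;
- every colouring of the subgraph induced on a set of density at least $\delta$ contains a monochromatic $K_s$.

Let $X_1,\dots,X_q$ be disjoint sets of *points*. A *transversal* is a tuple $(x_1,\dots,x_q)\in X_1\times\dots\times X_q$ together with a *label* from a given finite set. A *test* is a property that a uniformly random transversal has with probability at least $3/4$. A *cycle of length $j$* in a list of transversals is a cyclic alternating sequence of $j$ distinct members and $j$ distinct points, each point lying in both neighbouring members.

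The first lemma is a standard argument; compare [12].

**Lemma 3.** Let $b,q$ be positive integers, and let $|X_1|=\dots=|X_q|=P=1600b^2q^3$. Given at most $e^{bP}$ tests, there is a list of transversals with no cycle of length 2 or 3 in which every test is passed by at least $2bP$ members.

*Proof.* Take $10bP$ independent random transversals. By Hoeffding's inequality, a given test is passed by fewer than $5bP$ of them with probability at most $e^{-5bP/4}$. So with probability greater than $1/2$, every test is passed at least $5bP$ times.

The points of a cycle of length 2 or 3 lie in different sets $X_i$. Hence the expected number of such cycles is at most $(10bq)^2+(10bq)^3\le 5bP/4$. With probability at least $1/2$ there are at most $5bP/2$ of them. Take an outcome with both properties and delete one member of each such cycle. ∎

To *glue* along such a list, replace every point by a graph, called its *block*. Then, for each member of the list, add some *cross edges* between its blocks. Since there are no cycles of length 2, the cross edges between two given blocks come from one member. Since there are also no cycles of length 3, **every clique lies in one block or in the blocks of one member.**

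**Lemma 4.** If there is an $(s,1/2;m,N)$-graph and $0<\delta\le1$, then there is an $(s,\delta;q,1600q^5N)$-graph with $q=m\lceil128/\delta^2\rceil$.

*Proof.* Let $G$ be the given graph, and put $d=\lceil128/\delta^2\rceil$, $b=q$ and $P=1600q^5$. A label is a map $\phi:[q]\to[m]$.

Let $A$ be a set of points of density at least $\delta/2$. Call $a\in[m]$ *good* for a transversal if at least $\delta d/4$ indices $i$ satisfy $x_i\in A$ and $\phi(i)=a$. For a random transversal, this count is a sum of independent indicators with mean at least $\delta d/2$. By Chebyshev's inequality, $a$ fails to be good with probability at most $8/(\delta d)\le1/16$. By Markov's inequality, "at least $3m/4$ values are good" is a test. There are at most $2^{qP}$ sets $A$, so Lemma 3 applies to these tests.

Glue along the resulting list, with independent sets of size $N$ as blocks. For each member, define a map $\psi$ from its blocks to $V(G)$ by sending each vertex in the block of $x_i$ to a uniformly random vertex of class $\phi(i)$. All these choices, over all members, are independent. Join two vertices of the member if their images are adjacent in $G$. The glued graph is $K_{s+1}$-free, and the blocks of each $X_i$ together form an independent class of size $PN$.

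Call the sets $\psi^{-1}(C)$, where $C\subseteq V(G)$ and $|C|<mN/2$, the *containers* of the member. A set of vertices of the member that lies in no container spans a copy of an induced subgraph of $G$ on at least $mN/2$ vertices. Every colouring of it therefore contains a monochromatic $K_s$.

Fix a vertex set $W$ of density at least $\delta$. The points whose blocks contain at least $\delta N/2$ vertices of $W$ form a set $A$ of density at least $\delta/2$. Consider a member that passes the test for $A$. Each good class of $G$ receives at least $\delta^2dN/8\ge16N$ vertices of $W$. Each set $C$ as above misses at least $mN/4$ vertices in good classes. So the probability that the part of $W$ in this member lies in a container is at most
$$2^{mN}e^{-4mN}\le e^{-N}.$$
This happens for all members passing the test with probability at most $e^{-2qPN}$. A union bound over the at most $2^{qPN}$ sets $W$ completes the proof. ∎

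## 3. The inductive step

For $k\ge2$, put
$$s(k)=\begin{cases}k/2&k\text{ even},\\ k-1&k\text{ odd},\end{cases}\qquad\qquad \beta_k=k^{-20000k}.$$

**Proposition 5.** Let $k\ge2$, $s=s(k)$ and $\beta=\beta_k$. Let $H$ be an $(s,\beta^4;m,N)$-graph with $m\le\beta^{-39}$ and $h:=mN\le\beta^{-2000}$. Then there is a $(k,1/2;m/\beta,N^*)$-graph with $N^*\le\beta^{-250}N$.

For even $k$ the idea is as follows. If two completely joined copies of $H$ are both rich in red cliques $K_s$, then almost all edges between them are blue, or else there is a red $K_k$. We arrange that these forced edges themselves form copies of $K_k$. To avoid $K_{k+1}$, we place the copies of $H$ along lines in a plane, so that only two of them can meet a clique in more than one vertex each.

### 3.1. Construction

Put
$$Q=16^k,\qquad \gamma=\frac1{2Q^2},\qquad \rho=\frac1{16k^2},\qquad q=\frac1\beta .$$
Choose a prime $p$ with $3Qm<p\le6Qm$, so that $p\le\beta^{-40}$. Let $\mathbb F=\mathbb F_p$. Put $b=2kqp^2$, and take point sets $X_1,\dots,X_q$ of size $P=1600b^2q^3\le\beta^{-168}$.

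**Blocks.** Let $a(v)\in[m]$ be the class of $v\in V(H)$. Every block is a copy of the following graph on $\mathbb F^2\times V(H)$. For each $\lambda\in[Q]$ and $z\in\mathbb F^2$, place a copy of $H$, called a *$\lambda$-copy*, on
$$\{(z+a(v)(1,\lambda),\,v):v\in V(H)\}.$$
For each $\lambda$, the $\lambda$-copies partition the vertices of the block. Projection to $V(H)$ is a homomorphism, so the block is $K_{s+1}$-free. We call each set $\{z\}\times V(H)$ in a block a *cell*.

**Labels.** A label gives each of the $q$ blocks of a transversal a *name* $t\in[Q]$, a *role* in $[k]$ and a *shift* $y\in\mathbb F^2$. Let $\kappa=1$ if $k$ is even and $\kappa=2$ if $k$ is odd. Relative to this transversal, the vertex $((z_1,z_2),v)$ of the block has *location*
$$(z_1,\,z_2+\kappa tz_1)+y\in\mathbb F^2 .$$

Each block has exactly one cell at each location. A $\lambda$-copy in a block named $t$ is located on a line of slope $\lambda+\kappa t$. Each line of that slope carries exactly $p$ of the block's $\lambda$-copies. The two ends of an edge inside a block have different locations, because they come from different classes of $H$ and $p>m$.

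For $t,t'\in[Q]$, define
$$\lambda(t,t')=\begin{cases}t'&k\text{ even},\\ t'-t&k\text{ odd}.\end{cases}$$
Since $p>3Q$, for $\lambda\in[Q]$ we have
$$\lambda+\kappa t=t+t'\text{ in }\mathbb F\quad\Longleftrightarrow\quad\lambda=\lambda(t,t')\text{ as integers}.\tag{1}$$

**Cross edges.** Consider two blocks of a transversal that have different roles and different names $t,t'$. Join a vertex of one to a vertex of the other if their locations lie on a common line of slope $t+t'$. Equal locations are allowed. There are no other cross edges.

**Tests.** Let $t_1<\dots<t_k$ be in $[Q]$. Let $A_1,\dots,A_k$ be sets of cells, of densities $\alpha_i\ge\gamma/2$ among all $qPp^2$ cells. Given a transversal, let $n_i(z)$ count its blocks with name $t_i$ and role $i$ whose cell at location $z$ belongs to $A_i$.

For a random transversal, $n_i(z)$ is a sum of independent indicators. Since the shifts are uniform, its mean is
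$$\mu_i=\frac{q\alpha_i}{Qk}\ge\frac q{4kQ^3}\ge\beta^{-1/2}.$$
By Chernoff's inequality, the property
$$\mu_i/2\le n_i(z)\le2\mu_i\quad\text{for all }i\in[k],\ z\in\mathbb F^2\tag{2}$$
fails with probability at most $2kp^2\exp(-\beta^{-1/2}/8)<1/4$. So it is a test. There are at most $Q^k2^{kqPp^2}\le e^{bP}$ such tests.

Apply Lemma 3, and let $G$ be the graph obtained by gluing. For $j\in[q]$ and $a\in[m]$, the vertices $(z,v)$ with $a(v)=a$ in the blocks of $X_j$ form an independent set. This gives $qm=m/\beta$ classes, each of size $Pp^2N\le\beta^{-250}N$.

### 3.2. There is no $K_{k+1}$

A clique inside one block has at most $s$ vertices. Let $K$ be a clique that meets at least two blocks. It lies in one transversal, and the blocks it meets have distinct roles and distinct names. If it has only one vertex in each of these blocks, then $|K|\le k$.

Otherwise, $K$ contains an edge $uu'$ of a $\lambda$-copy in a block named $t$. Suppose that $K$ also meets a block named $t'$. Both $u$ and $u'$ are adjacent to a vertex of that block, so the line through their two distinct locations has slope $t+t'$. By (1), $\lambda=\lambda(t,t')$. This determines $t'$, so $K$ meets exactly two blocks.

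If $k$ is even, then $|K|\le2s=k$. If $k$ is odd, then $t'=t+\lambda>t$. The second block contains only one vertex of $K$, since otherwise the same argument would give $t>t'$. Hence $|K|\le s+1=k$.

### 3.3. Rich sets

Let $W\subseteq V(G)$ have density at least $1/2$. Suppose, for a contradiction, that $G[W]$ is coloured with no monochromatic $K_k$.

Call a subset of $W$ *red-rich* if each of its subsets of size at least $\beta^2h$ contains a red $K_s$. Define *blue-rich* in the same way. Subsets of rich sets are rich.

**Claim 6.** The intersection of $W$ with any $\lambda$-copy can be partitioned into a red-rich set and a blue-rich set.

*Proof.* Repeatedly remove sets of size at least $\beta^2h$ that contain no red $K_s$. What remains is red-rich. At most $\beta^{-2}$ sets are removed, so any $\beta^2h$ vertices of their union include at least $\beta^4h$ vertices of one of them. By the assumption on $H$, these vertices span a monochromatic $K_s$, which must be blue. ∎

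**Claim 7.** Let $A,B\subseteq W$ be disjoint, completely joined sets of size at most $h$. Suppose that $A$ is red-rich and, if $k$ is even, that $B$ is red-rich too. Then at most $\rho|A||B|+\beta h^2$ edges between $A$ and $B$ are red.

*Proof.* If $k$ is odd, then each vertex of $B$ has fewer than $\beta^2h$ red neighbours in $A$, since there is no red $K_{s+1}$. This gives the bound.

Let $k$ be even, and suppose the bound fails. Then $|A|,|B|\ge\beta h$, and the red density between them is at least $\rho$. Choose $d=2000k$ vertices of $B$ independently and uniformly, and let $A'$ be their common red neighbourhood in $A$. Since $\rho\ge k^{-6}$, convexity gives
$$\mathbb E|A'|\ge\rho^d\beta h\ge2\beta^2h.$$

Call an $s$-subset of $A$ *bad* if it has fewer than $\beta^2h$ common red neighbours in $B$. A bad set lies in $A'$ with probability at most $\beta^d$. Since $h\le\beta^{-2000}$, the expected number of bad sets in $A'$ is at most $h^s\beta^d\le\beta^2h$.

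Delete one vertex from each bad set in $A'$. For some outcome, at least $\beta^2h$ vertices remain. They contain a red $K_s$ that is not bad. Its common red neighbourhood in $B$ contains another red $K_s$, and together these form a red $K_k$, a contradiction. ∎

### 3.4. Choosing the names

Fix the partitions from Claim 6. For $u\in W$ and $\lambda\in[Q]$, let $\chi_u(\lambda)$ be the colour of the part containing $u$ in the $\lambda$-copy through $u$.

**Claim 8.** There are names $t_1<\dots<t_k$, a colour $c$, and sets $W_1,\dots,W_k\subseteq W$, each of density at least $\gamma$ in $V(G)$, such that
$$\chi_u(\lambda(t_i,t_j))=c\quad\text{whenever }u\in W_i,\ j\ne i\text{ and }\lambda(t_i,t_j)>0.$$

*Proof.* Let $k$ be even. At least $4^{-k}|W|$ vertices $u$ share the same restriction of $\chi_u$ to $[2k]$. Take this set as every $W_i$, and take $k$ names in $[2k]$ on which the restriction is constant.

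Let $k$ be odd. Choose $u_1,\dots,u_Q\in W$ independently and uniformly, and give each pair $t<t'$ in $[Q]$ the colour $\chi_{u_t}(t'-t)$. Since $Q\ge R(2k;2)$, there is always a monochromatic set of size $2k$. So there are a fixed $2k$-set $T$ and a colour $c$ such that $T$ is monochromatic in colour $c$ with probability at least $Q^{-2k}$.

By independence, this probability equals $\prod_{t\in T}\pi_t$, where $\pi_t$ is the proportion of $u\in W$ such that $\chi_u(t'-t)=c$ for all $t'\in T$ with $t'>t$. Hence at least $k$ elements $t\in T$ have $\pi_t\ge Q^{-2}$. Take $k$ of these as the names, and take the corresponding subsets of $W$ as the $W_i$. ∎

By symmetry, we may assume that $c$ is red.

### 3.5. A blue clique

Let $g=\lceil\gamma h/2\rceil$, and let $A_i$ be the set of cells containing at least $g$ vertices of $W_i$. Each $A_i$ has density at least $\gamma/2$. So some transversal in our list satisfies (2) for these names and sets. We work inside this transversal.

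Form $U_i$ by taking exactly $g$ vertices of $W_i$ from each cell of $A_i$ that lies in a block with name $t_i$ and role $i$. By (2), the set $U_i$ has between $g\mu_i/2$ and $2g\mu_i$ vertices at every location.

Fix $i<j$. There are $p^3$ ordered pairs of locations on a common line of slope $t_i+t_j$. Therefore
$$e(U_i,U_j)\le4p^3g^2\mu_i\mu_j.$$

Split $U_i$ into pieces according to the $\lambda(t_i,t_j)$-copies. Split $U_j$ according to the $\lambda(t_j,t_i)$-copies if $k$ is even, and according to cells if $k$ is odd. By (1), each piece is located on one of the $p$ lines of slope $t_i+t_j$. Each such line carries at most $qp$ pieces of $U_i$ and at most $qp$ pieces of $U_j$.

The edges between $U_i$ and $U_j$ therefore split into at most $q^2p^3$ complete bipartite graphs between pieces. By Claim 8, each of these satisfies the hypotheses of Claim 7. So the number of red edges between $U_i$ and $U_j$ is at most
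$$4\rho p^3g^2\mu_i\mu_j+\beta h^2q^2p^3.\tag{3}$$

Now choose $z\in\mathbb F^2$ and $\tau\in\mathbb F$ independently and uniformly, and put
$$z^{(i)}=z+\tau(t_i,t_i^2)\qquad(i\in[k]).$$
For each $i$, independently choose a uniform vertex $u_i\in U_i$ at location $z^{(i)}$. Since
$$z^{(i)}-z^{(j)}=\tau(t_i-t_j)\,(1,\,t_i+t_j),$$
the vertices $u_1,\dots,u_k$ form a clique. The same identity shows that $(z^{(i)},z^{(j)})$ is uniform over the $p^3$ pairs of locations counted above.

So any given edge between $U_i$ and $U_j$ equals $u_iu_j$ with probability at most $4/(p^3g^2\mu_i\mu_j)$. Using (3), together with $h/g\le4Q^2$ and $q/\mu_i,\,q/\mu_j\le4kQ^3$, we obtain
$$\Pr(u_iu_j\text{ is red})\le16\rho+2^{10}k^2Q^{10}\beta\le\frac2{k^2}.$$
As $\binom k2\cdot 2/k^2<1$, some outcome is a blue $K_k$ in $W$. This contradiction proves Proposition 5. ∎

## 4. Proof of Theorem 1

Put $\Pi_1=1$ and $\Pi_k=\Pi_{s(k)}/\beta_k$. The sequence $k,s(k),s(s(k)),\dots,1$ at least halves every two steps, so its sum is at most $4k$. Hence $\Pi_k\le\beta_k^{-4}$ and $\Pi_{s(k)}\le\beta_k^{-3}$.

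We show by induction that there is a $(k,1/2;m_k,N_k)$-graph with
$$m_k\le\Pi_k^{10}\qquad\text{and}\qquad N_k\le\Pi_k^{450}.$$
For $k=1$, take a single vertex. For $k\ge2$, write $s=s(k)$ and $\beta=\beta_k$. Apply Lemma 4 with $\delta=\beta^4$ to the graph for $s$. This gives an $(s,\beta^4;m,N)$-graph with
$$m\le\beta^{-9}\Pi_s^{10}\le\beta^{-39},\qquad N\le\beta^{-196}\Pi_s^{450},\qquad mN\le\beta^{-1585}.$$
Proposition 5 then gives
$$m_k\le\beta^{-10}\Pi_s^{10}=\Pi_k^{10},\qquad N_k\le\beta^{-446}\Pi_s^{450}\le\Pi_k^{450}.$$
This completes the induction, and so $f(k;2)\le m_kN_k\le\beta_k^{-1840}=k^{O(k)}$. ∎

The factor $\log k$ comes from Claim 7. We need the red density to be of order $k^{-2}$, and dependent random choice raises this density to a power of order $k$.

## 5. Proof of Theorem 2

The notation of this section is independent of Sections 2–4. Let $R=R(k;r)$ and $M=\binom k2$. Let $C_0$ be a large absolute integer constant, and put
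$$\varepsilon=R^{-C_0},\qquad n=\varepsilon^{-18k},\qquad p=n^{-4/(2k+3)},\qquad\eta=\varepsilon^{1/5}.$$
Note that $\varepsilon^{36}\le p\le\varepsilon$. All implicit constants below are absolute and do not depend on $C_0$.

The standard bound $R>(k-1)^r$ gives $k,r,M\le R$. Colouring $K_R$ at random shows that $r^{M-1}\le R^k$. Hence $(4r)^M=R^{O(k)}$.

We suppose that $f(k;r)>n$ and derive a contradiction.

### 5.1. Typical graphs

Let $G\sim G(n,p)$ and put $\Gamma(e)=\mathbf 1[e\in G]/p$. For a $k$-set $x\subseteq[n]$, list its pairs in lexicographic order as $e_1(x),\dots,e_M(x)$. Define
$$T=\sum_{0\le j<l\le M}\ \sum_{x,x'}\bigl(1+\Gamma(e_l(x))\bigr)\prod_{i\le j}\Gamma(e_i(x))\,\Gamma(e_i(x')),$$
where the inner sum is over $k$-sets with $e_l(x)=e_l(x')$ and $|x\cap x'|\ge3$.

There are at most $2^kn^{2k-v}$ pairs $x,x'$ with $|x\cap x'|=v$. Each corresponding term has expectation at most $2p^{1-\binom v2}$. For $3\le v\le k$,
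$$n^{v-2}p^{\binom v2-1}=n^{(v-2)(2k+1-2v)/(2k+3)}\ge n^{1/9},$$
since the exponent is concave in $v$ and the inequality holds at both endpoints. Thus $\mathbb ET\le R^{O(k)}n^{2k-2-1/9}$.

The expected number of edges lying in a $K_{k+1}$ is at most $n^{k+1}p^{\binom{k+1}2}\le pn^{2-2/9}$. By Markov's inequality, there is an event $\mathcal A_0$ of probability at least $1/2$ on which:

- $e(G)\le4pn^2$;
- at most $\varepsilon pn^2$ edges lie in a $K_{k+1}$;
- $T\le R^{O(k)}n^{2k-2-1/9}$.

For each $G\in\mathcal A_0$, give colour $0$ to the edges that lie in a $K_{k+1}$. The remaining graph is $K_{k+1}$-free. Since $f(k;r)>n$, we can fix a colouring of it with colours $1,\dots,r$ and no monochromatic $K_k$. Let $X_e$ be the colour of the pair $e$, with $X_e=*$ if $e\notin G$.

### 5.2. Conditioning until the occupation probabilities are stable

Let $\pi(*)=1-p$ and $\pi(c)=p/(r+1)$ for $0\le c\le r$. Write $D$ for relative entropy, $\mathrm H$ for entropy and $I$ for mutual information. For a nonempty event $\mathcal A\subseteq\mathcal A_0$, let $q_e^{\mathcal A}$ be the law of $X_e$ given $\mathcal A$. Put
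$$\Phi(\mathcal A)=\sum_eD(q_e^{\mathcal A}\,\|\,\pi),\qquad L(\mathcal A)=\ln\frac1{\Pr(\mathcal A)}.$$
Relative entropy with respect to a product measure is superadditive, so
$$\sum_eD\bigl(\mathrm{Ber}(\Pr(e\in G\mid\mathcal A))\,\big\|\,\mathrm{Ber}(p)\bigr)\le L(\mathcal A).\tag{4}$$
The chain rule then gives $0\le\Phi(\mathcal A)\le L(\mathcal A)+4pn^2\ln(r+1)$.

Let $K=\varepsilon^{-1/4}$, and choose $\mathcal A$ to maximise $\Phi(\mathcal A)-KL(\mathcal A)$. Comparison with $\mathcal A_0$ gives $(K-1)L(\mathcal A)\le K+4pn^2\ln(r+1)$. Therefore
$$L(\mathcal A)\le R^{O(1)}\varepsilon^{1/4}pn^2.\tag{5}$$

**From now on, $G$ is conditioned on $\mathcal A$**, and we write $q_e=q_e^{\mathcal A}$. Let $Z$ be any function of $G$. By maximality, each value $z$ that it takes satisfies
$$\Phi(\mathcal A\cap\{Z=z\})-\Phi(\mathcal A)\le K\ln\frac1{\Pr(Z=z)}.$$
Averaging over $z$ yields
$$\sum_eI(X_e;Z)\le K\,\mathrm H(Z).\tag{6}$$

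### 5.3. Ramsey's theorem for the occupation probabilities

Call a pair $e$ *bad* if $\Pr(e\in G)<p/2$ or $q_e(0)>p/4$. A pair of the first kind contributes at least $p/8$ to (4). There are at most $4\varepsilon n^2$ pairs of the second kind. So by (5), there are at most $R^{O(1)}\varepsilon^{1/4}n^2$ bad pairs.

Assign to every other pair $e$ a colour $c\in[r]$ with $q_e(c)\ge p/(4r)$. A uniformly random $R$-subset of $[n]$ contains no bad pair with probability at least $1/2$. In that case, select a $k$-subset that is monochromatic in the assigned colours. Some colour $c$ is selected with probability at least $1/(2r)$. Fix this colour, and let $\nu$ be the law of the selected $k$-set given that its colour is $c$.

For any weight function $\sigma$ on $k$-sets, define its $l$-th marginal by
$$\sigma^l(e)=\sum_{x:\,e_l(x)=e}\sigma(x).$$
The distribution $\nu$ does not depend on $G$, and it satisfies
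$$\nu(x)\le2r(R/n)^k,\qquad\nu^l(e)\le2r(R/n)^2.\tag{7}$$

Put $Y(e)=\mathbf 1[X_e=c]/q_e(c)$ if $e$ was assigned the colour $c$, and $Y(e)=0$ otherwise. Then $Y\le4r\Gamma$. Since $G$ has no $K_k$ in colour $c$,
$$\prod_{i\le M}Y(e_i(x))=0\quad\text{for every }x.\tag{8}$$

### 5.4. Vertex fingerprints

Take $3M$ random *samples* $V_j,V_j',V_j''\subseteq[n]$, for $j\in[M]$. Each contains each vertex with probability $\varepsilon$, and all these choices are independent of each other and of $G$. The *fingerprint* $Z$ lists $X_e$ for all pairs $e$ that meet some sample. Call a quantity *known* if it is determined by the samples and $Z$.

**Lemma 9.** If $\psi$ is known and $0\le\psi\le\nu^l$ for a fixed $l$, then
$$\Bigl|\mathbb E\sum_e\psi(e)(Y(e)-1)\Bigr|\le\eta.$$

*Proof.* We have
$$\sum_e\mathrm H(X_e)\le\sum_e\mathbb E\ln\frac1{\pi(X_e)}\le R^{O(1)}\ln(1/\varepsilon)\,pn^2.$$
A given pair meets a sample with probability at most $6M\varepsilon$. Apply (6) for each fixed choice of samples, use subadditivity of entropy, and average. This gives
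$$\sum_eI(X_e;Z\mid\text{samples})\le6MK\varepsilon\sum_e\mathrm H(X_e)\le R^{O(1)}\varepsilon^{1/2}pn^2.$$

Let $q_e'$ be the law of $X_e$ given the samples and $Z$. For $|y|\le1$, the variational inequality for relative entropy gives
$$y\bigl(q'_e(c)-q_e(c)\bigr)\le D(q'_e\|q_e)+q_e(c)(\exp(y)-1-y)\le D(q'_e\|q_e)+y^2q_e(c).$$
Let $g$ be known, with values in $[0,1]$. Take $y=\pm\varepsilon^{1/4}g(e)$, sum over $e$, and take expectations. Since $\sum_eq_e(c)\le4pn^2$, we get
$$\Bigl|\mathbb E\sum_eg(e)\bigl(\mathbf 1[X_e=c]-q_e(c)\bigr)\Bigr|\le R^{O(1)}\varepsilon^{1/4}pn^2.$$
The function $\psi$ is supported on pairs assigned the colour $c$. On these, (7) gives $\psi(e)/q_e(c)\le8r^2R^2/(pn^2)$. Rescaling this ratio to obtain $g$ proves the lemma, provided $C_0$ is large. ∎

Say that a random weight function $\sigma$ has *order $j$* if
$$\sigma(x)=s(x)\,\nu(x)\prod_{i\le j}Y(e_i(x))$$
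for some known $s$ with values in $[0,1]$. A sample $V$ is *fresh* for a quantity if that quantity is determined by $G$ and the other samples. For $l>j$ and a sample $V$ that is fresh for $\sigma$, estimate $\sigma^l$ by
$$\hat\sigma^l(e)=\varepsilon^{2-k}\sum_{x:\ e_l(x)=e,\ x\setminus e\subseteq V}\sigma(x).$$
This estimate is known, because in every summand each pair $e_i(x)$ with $i\le j$ meets $V$.

**Lemma 10.** In this setting, $\mathbb E\sum_e(1+Y(e))\,|\hat\sigma^l(e)-\sigma^l(e)|\le\eta$.

*Proof.* Fix $G$ and all samples other than $V$. The estimate is unbiased. Its terms for $x$ and $x'$ are independent unless $|x\cap x'|\ge3$, and in that case their covariance is at most $\varepsilon^{-k}\sigma(x)\sigma(x')$. By (7),
$$\sigma(x)\le R^{O(k)}n^{-k}\prod_{i\le j}\Gamma(e_i(x)).$$
Consequently,
$$\sum_e(1+\Gamma(e))\operatorname{Var}\hat\sigma^l(e)\le R^{O(k)}\varepsilon^{-k}n^{-2k}\,T\le R^{O(k)}\varepsilon^kn^{-2}.$$
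Also $1+Y\le4r(1+\Gamma)$ and $\sum_e(1+\Gamma(e))\le5n^2$. By Cauchy–Schwarz, the expectation in the lemma is at most $R^{O(k)}\varepsilon^{k/2}$. This is at most $\eta$ when $C_0$ is large. ∎

### 5.5. Inserting the edges one at a time

Set $\nu_0=\nu$. For $j=1,\dots,M$, compute $\hat\nu_{j-1}^{\,j}$ using the sample $V_j$, and put
$$w_j(e)=\min\Bigl\{1,\frac{\nu^j(e)}{\hat\nu_{j-1}^{\,j}(e)}\Bigr\},\qquad \nu_j(x)=\nu_{j-1}(x)\,w_j(e_j(x))\,Y(e_j(x)).$$
Here $w_j(e)=1$ if the denominator is zero. Then $w_j$ is known, and $\nu_j$ has order $j$ and is determined by $G,V_1,\dots,V_j$. Write $\Delta_j=|\hat\nu_{j-1}^{\,j}-\nu_{j-1}^j|$.

**One insertion changes little.** Let $s$ be a known function with values in $[0,1]$ for which $V_j''$ is fresh. We claim that
$$\Bigl|\mathbb E\sum_xs(x)\nu_j(x)-\mathbb E\sum_xs(x)\,w_j(e_j(x))\,\nu_{j-1}(x)\Bigr|\le3\eta.\tag{9}$$

Put $\sigma=s\nu_{j-1}$. The difference in (9) equals $\mathbb E\sum_ew_j(e)\sigma^j(e)(Y(e)-1)$. Compute $\hat\sigma^j$ using $V_j''$, and let $\psi=\min\{w_j\hat\sigma^j,\nu^j\}$, which is known. Since $w_j\sigma^j\le w_j\nu_{j-1}^j\le\nu^j+\Delta_j$, we have
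$$|w_j\sigma^j-\psi|\le\Delta_j+|\hat\sigma^j-\sigma^j|.$$
Applying Lemma 9 to $\psi$ and Lemma 10 to the two error terms gives (9).

**The marginals do not grow much.** For $l>j$, let
$$a_{j,l}=\mathbb E\sum_e\bigl(\nu_j^l(e)-\nu^l(e)\bigr)_+,$$
so that $a_{0,l}=0$. For $j\ge1$, compute $\hat\nu_j^{\,l}$ using $V_j'$, and let $S=\{e:\hat\nu_j^{\,l}(e)>\nu^l(e)\}$.

All real numbers $y,\hat y$ satisfy $y_+\le y\,\mathbf 1[\hat y>0]+|y-\hat y|$. Use this with Lemma 10, and then use (9) with $s(x)=\mathbf 1[e_l(x)\in S]$ and the bound $w_j\le1$. We obtain
$$a_{j,l}\le\mathbb E\sum_{e\in S}(\nu_j^l-\nu^l)(e)+\eta\le\mathbb E\sum_{e\in S}(\nu_{j-1}^l-\nu^l)(e)+4\eta\le a_{j-1,l}+4\eta.$$
Hence $a_{j,l}\le4j\eta$.

**The total weight survives.** Let $m_j=\mathbb E\sum_x\nu_j(x)$, so that $m_0=1$. Pointwise,
$$w_j\nu_{j-1}^j\ge\min\{\hat\nu_{j-1}^{\,j},\nu^j\}-\Delta_j\ge\min\{\nu_{j-1}^j,\nu^j\}-2\Delta_j.$$
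By Lemma 10 and (9) with $s=1$,
$$m_j\ge m_{j-1}-a_{j-1,j}-5\eta\ge m_{j-1}-5M\eta.$$
Thus $m_M\ge1-5M^2\eta>0$ when $C_0$ is large. But $\nu_M$ vanishes identically by (8). This contradiction shows that $f(k;r)\le n=R^{18C_0k}$. ∎
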